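\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\I}{\mathbf{I}}
\newcommand{\R}{\mathbb{R}}

\title[Hessian potential estimates]{Hessian potential estimates and Schauder regularity for $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass{35B65, 35J60, 35B45.}
\keywords{$k$-Hessian equations, Schauder estimates, Pogorelov estimates, Dini condition}

\begin{abstract}
We prove a Pogorelov-type estimate for $\sigma_k(D^2u)=f$, $2\le k\le n$, in which $f$ enters only through its positive bounds and its Dini potential. We then bound the modulus of continuity of $D^2u$ by a weighted potential. Consequently, for positive $f\in C^{\beta}$, strictly $k$-convex solutions are locally $C^{2,\beta}$, and the Dirichlet problem with smooth boundary data has a classical solution. For merely continuous $f$ we obtain partial $C^{1,\gamma}$ regularity for all $\gamma<1$.
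\end{abstract}
\maketitle

\section{Introduction}

We study the second derivatives of solutions to the $k$-Hessian equation
\begin{equation}\label{eq}
\sigma_k(D^2u)=f\quad\text{in }\Omega.
\end{equation}
Here $\Omega\subset\R^n$ is a bounded open set, $2\le k\le n$, $\sigma_k(X)$ is the $k$-th elementary symmetric function of the eigenvalues of $X$, and
\begin{equation}\label{bounds}
f\in C(\Omega),\qquad 0<\lambda\le f\le\Lambda .
\end{equation}
The equation is elliptic in the cone $\Gamma_k=\{X:\sigma_1(X),\dots,\sigma_k(X)>0\}$. A function is \emph{$k$-convex} if its Hessian lies in $\overline{\Gamma_k}$ in the viscosity sense. A \emph{solution} always means a continuous $k$-convex viscosity solution.

Equation \eqref{eq} connects the Poisson equation ($k=1$) with the Monge-Amp\`ere equation ($k=n$). It is the model for prescribed curvature problems in hypersurface theory and conformal geometry; see \cite{W2}. For smooth data the Dirichlet problem was solved by Caffarelli, Nirenberg and Spruck \cite{CNS}; see also \cite{T1}. Local solutions can be singular when $k\ge3$ \cite{U2}. Chou and Wang \cite{CW} proved the appropriate substitute for an interior estimate: $D^2u$ is bounded inside any compactly contained set $\{w>u\}$ with $w$ $k$-convex. These Hessian estimates use two derivatives of $f$.

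The Schauder problem asks whether H\"older continuity of $f$ is enough. For $k=n$ it was solved by Caffarelli \cite{C}, and Jian and Wang \cite{JW} treated Dini data. Their proofs rest on convexity and affine invariance, both of which are lost for $k<n$. For the recent theory in the case $k=2$, see Lyu \cite{Ly} and the references there. For general $k$, perturbation methods apply to solutions that are already close to a quadratic polynomial \cite{Sa,LZ,Fa}. To our knowledge the problem has remained open for $3\le k\le n-1$, even for zero boundary values in a ball. We settle its interior form for every $k$.

For the Poisson equation one has the classical bound
\[
|D^2u(x)|\le C\Big(h^{-2}\sup_{B(x,h)}|u|+|f(x)|+\I^f(h)\Big),
\]
where the \emph{Dini potential} of $f$ is
\[
\I^f(h):=\int_0^h\omega_f(r)\,\frac{dr}{r},\qquad
\omega_f(r):=\sup_{\substack{x,y\in\Omega\\|x-y|\le r}}|f(x)-f(y)|.
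\]
The same potential controls the Hessian for \eqref{eq}.

\begin{thm}[Hessian potential estimate]\label{thm:main}
Let $\Omega\subset B_1(0)$ and let $u\in C^3(\Omega)$ solve \eqref{eq}, \eqref{bounds}. Let $w\in C^2(\Omega)$ be $k$-convex with $V:=\{w>u\}\Subset\Omega$, and assume that $|Du|+|Dw|+|D^2w|\le L$ in $V$. There are $\varepsilon_0=\varepsilon_0(n,\lambda)>0$ and $C=C(n,\lambda,\Lambda,L)$ such that
\begin{equation}\label{est}
(w-u)^{24}\,|D^2u|\le \frac{C}{h}\quad\text{in }V
\end{equation}
for every $h\in(0,1]$ with $\I^f(h)\le\varepsilon_0$.
\end{thm}

\begin{rem}
Three comments on \eqref{est} are in order.
\begin{enumerate}
\item For $f\in C^\beta$ the right-hand side becomes $C_\beta(1+[f]_{C^\beta}^{1/\beta})$. We have not optimized the exponent $24$.
\item The bound on $Du$ requires no regularity of $f$; see Lemma~\ref{lem:grad}.
\item Continuity of $f$ cannot replace the Dini condition. Following an example of X.-J.~Wang for $k=n=2$, put $l=\log|\log(x_1^2+x_2^2)|$ and $u=x_1^2/l+x_2^2\,l+x_3^2+\dots+x_k^2$. Near the origin, $u$ is convex and $\sigma_k(D^2u)$ is positive and continuous. Moreover $u\in C^{1,\gamma}$ for all $\gamma<1$, but $D^2u$ is unbounded.
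\end{enumerate}
\end{rem}

Call a bounded smooth domain \emph{admissible} if the principal curvatures of its boundary lie in $\Gamma_{k-1}$. Balls and ellipsoids are admissible. We say that $u$ is \emph{strictly $k$-convex at $x_0$} if there are an admissible domain $U\Subset\Omega$ containing $x_0$ and a $k$-convex $w\in C(\overline U)$ with
\[
w\le u\ \text{ on }\partial U,\qquad w(x_0)>u(x_0).
\]
For $\alpha\in(0,1)$ define the weighted potential
\[
\I^f_\alpha(h):=\int_0^\infty\min\Big\{1,\Big(\frac hr\Big)^{\alpha}\Big\}\,\omega_f(r)\,\frac{dr}{r}.
\]
For $h,\theta\in(0,1)$ it is at most $\I^f(h^\theta)+Ch^{\alpha(1-\theta)}$. If $f\in C^\beta$ and $\beta<\alpha$, it is at most $Ch^\beta$.

\begin{thm}[Hessian continuity via potential]\label{thm:cont}
Let $u$ solve \eqref{eq}, \eqref{bounds} with $\I^f(1)<\infty$. Then $u$ is $C^2$ near $x_0$ if and only if it is strictly $k$-convex at $x_0$. If this holds at every point, then for $\alpha\in(0,1)$ and $\Omega'\Subset\Omega''\Subset\Omega$,
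\begin{equation}\label{modulus}
|D^2u(x_1)-D^2u(x_2)|\le C|x_1-x_2|^\alpha+C\,\I^f_\alpha(|x_1-x_2|)
\end{equation}
for all $x_1,x_2\in\Omega'$. The constant depends only on $n$, $\lambda$, $\Lambda$, $\alpha$, $\omega_f$, $\dist(\Omega',\partial\Omega'')$ and $\|D^2u\|_{L^\infty(\Omega'')}$.
\end{thm}

Strict $k$-convexity holds in the standard situations.

\begin{cor}\label{cor}
Let $u$ solve \eqref{eq}, \eqref{bounds} with $\I^f(1)<\infty$. Suppose that one of the following holds:
\begin{enumerate}
\item $\Omega$ is admissible, $u\in C(\overline\Omega)$, and $u|_{\partial\Omega}$ is smooth;
\item $u\in C(\overline\Omega)$ and $u=0$ on $\partial\Omega$;
\item $u\in C^{1,\gamma}_{\rm loc}(\Omega)$ for some $\gamma\in(1-2/k,1]$.
\end{enumerate}
Then $u\in C^2(\Omega)$ and \eqref{modulus} holds. If $f\in C^\beta$ with $0<\beta<1$, then $u\in C^{2,\beta}_{\rm loc}(\Omega)$. In particular, the Dirichlet problem in an admissible domain with smooth boundary values and positive Dini right-hand side has a unique solution in $C^2(\Omega)\cap C(\overline\Omega)$.
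\end{cor}

For $k=n$ the exponent in (3) is that of Urbas \cite{U1}. For $k\ge3$ it is optimal, since Pogorelov's example in $k$ variables is $C^{1,1-2/k}$ and has a smooth positive right-hand side. Without the Dini condition we prove the following.

\begin{thm}\label{thm:partial}
Let $u$ solve \eqref{eq}, \eqref{bounds}. There is an open subset of $\Omega$ of full measure on which $u$ is locally $C^{1,\gamma}$ for every $\gamma<1$. If $\I^f(1)<\infty$, then $u$ is $C^2$ on this set.
\end{thm}

Our excess decay iteration follows that of Cui's gradient potential estimate for linearized Monge-Amp\`ere equations \cite{Cu}. There the excess is measured on sets adapted to the operator, the normalizing matrices may grow by a factor close to one at each scale, and the contributions of the data are summed into a potential. In Section~\ref{sec:cont} we carry out this scheme for \eqref{eq}, with ellipsoids of the linearized operator in place of sections. Such normalizations go back to \cite{C}; see \cite{CX} for the complex Monge-Amp\`ere equation and \cite{W1} for the form of \eqref{modulus}.

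The scheme needs an initial scale. For $k=n$ this comes from John's lemma; here it comes from Theorem~\ref{thm:main}. To prove that theorem we put a weight, expressed through $\I^f$, into a maximum principle for three collinear points. This argument borrows the concave correction of Ishii and Lions \cite{IL}, Korevaar's three-point function with variable weights \cite{Ko}, and the cutoff $w-u$ of \cite{CW}. The use of rotations is in the spirit of \cite{ITW}. A maximum principle proof of linear Schauder estimates is due to Brandt \cite{Br}.

Two parts of the Monge-Amp\`ere theory are not reached by our argument.

\begin{ques}
Let $3\le k\le n-1$.
\begin{enumerate}
\item In Corollary~\ref{cor}(1), does $f\in C^\beta(\overline\Omega)$ give $u\in C^{2,\beta}(\overline\Omega)$?
\item Under \eqref{bounds} alone, are strictly $k$-convex solutions in $W^{2,p}_{\rm loc}$ for all $p<\infty$?
\end{enumerate}
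\end{ques}

Section~\ref{sec:pre} contains the auxiliary results. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the remaining statements in Section~\ref{sec:cont}.

\section{Preliminaries}\label{sec:pre}

We write $X[y]=Xy\cdot y$ and $A:X=\tr(AX)$, and $|X|$ is the operator norm. Set $F=\sigma_k^{1/k}$ on $\Gamma_k$, $F=0$ elsewhere, and $g=f^{1/k}$. Then \eqref{eq} is the viscosity equation $F(D^2u)=g$.

\subsection{Algebra of the operator}
The following facts are standard \cite{CNS,W2}. The cone $\Gamma_k$ is convex and stable under addition of nonnegative matrices, and $\sigma_k=0$ on $\partial\Gamma_k$. On $\overline{\Gamma_k}$ the function $F$ is concave and $1$-homogeneous. Hence, for $X\in\Gamma_k$ and $A=DF(X)$,
\begin{equation}\label{concave}
A:X=F(X),\qquad A:Y\ge F(Y)\quad\text{for all }Y\in\overline{\Gamma_k}.
\end{equation}
Let $\mu_1\ge\dots\ge\mu_n$ be the eigenvalues of $X$, and let $(\mu|i)$ denote $\mu$ with the $i$-th entry removed. Then $\sigma_{k-1}(\mu|i)>0$, $\sigma_{k-2}(\mu|ij)>0$, and $|X|\le(n-1)\mu_1$. The matrix $A$ is diagonal in any orthonormal eigenbasis of $X$, with entries
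\[
a_i=\frac{F(X)}{k\sigma_k(\mu)}\,\sigma_{k-1}(\mu|i).
\]
Inequalities of the next type are well known \cite{CW}; we include the short proof.

\begin{lem}\label{lem:alg}
For every $i$,
\[
a_1\le a_i,\qquad a_1\mu_1\ge n^{-2}F(X),\qquad a_i\mu_i^2\le C(n)\,a_1\mu_1^2 .
\]
\end{lem}

\begin{proof}
Put $\Sigma_j=\sigma_j(\mu|1)$. We have $\sigma_k(\mu)=\mu_1\Sigma_{k-1}+\Sigma_k>0$, $\Sigma_1\le(n-1)\mu_1$, and
\[
\sum_{i\ge2}\mu_i^2\,\sigma_{k-2}(\mu|1i)=\Sigma_1\Sigma_{k-1}-k\Sigma_k .
\]
The left side is nonnegative, so $\sigma_k(\mu)\le n\mu_1\Sigma_{k-1}$. This gives the second inequality. The right side is at most $2n\mu_1\Sigma_{k-1}$. The other two inequalities now follow from
\[
\sigma_{k-1}(\mu|i)=\Sigma_{k-1}+(\mu_1-\mu_i)\,\sigma_{k-2}(\mu|1i),\qquad 0\le\mu_1-\mu_i\le n\mu_1.\qedhere
\]
\end{proof}

\subsection{The Dirichlet problem}
\begin{lem}[\cite{CNS,T1,T2}]\label{lem:dir}
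Let $U$ be admissible, $0<g\in C(\overline U)$ and $\varphi\in C(\partial U)$. The problem $F(D^2u)=g$ in $U$, $u=\varphi$ on $\partial U$, has a unique solution in $C(\overline U)$. Continuous viscosity sub- and supersolutions obey the comparison principle. The solution depends continuously on $(g,\varphi)$ in the uniform norms, and it is smooth on $\overline U$ if the data are smooth.
\end{lem}

Thus every solution is locally a uniform limit of smooth solutions with mollified right-hand sides. We also use that mollification preserves $k$-convexity \cite{TW}. By concavity and approximation, the mollifications of a solution of \eqref{eq}, \eqref{bounds} satisfy $\sigma_k\ge\lambda$.

\subsection{Interior gradient estimate}
The gradient estimates in \cite{CW,T2} differentiate $f$. The method of \cite{IL} avoids this.

\begin{lem}\label{lem:grad}
If $u$ solves \eqref{eq}, \eqref{bounds} and $B(x_0,2R)\Subset\Omega$, then
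\[
\|Du\|_{L^\infty(B(x_0,R))}\le C(n)\big(R^{-1}\osc_{B(x_0,2R)}u+R\Lambda^{1/k}\big).
\]
\end{lem}

\begin{proof}
By approximation and scaling, it suffices to show $|Du(0)|\le b:=20(n+1)$ when $u$ is smooth on $\overline{B_1}$, $\osc u\le1$ and $0<F(D^2u)\le1$. Let $\varphi(\tau)=\tau-\tau^2/4$. We claim that
\[
u(x)-u(y)-b\varphi(|x-y|)-4|x|^2\le0\quad\text{on }\overline{B_1}\times\overline{B_1},
\]
which gives the bound on taking $x=0$.

At a positive maximum we would have $|x|<1/2$ and $0<|x-y|<1/2$. Put $e=(x-y)/|x-y|$, $X=D^2u(x)-8I$ and $Y=D^2u(y)$. Then
\[
X[\eta+\tau e]\le Y[\eta]-b\tau^2/2\qquad(\eta\in\R^n,\ \tau\in\R).
\]
Hence $N:=-X[e]\ge b/2$. The matrix $Y_0:=X+N^{-1}Xe\otimes Xe$ satisfies $Y_0e=0$ and $Y_0[\eta]=\max_\tau X[\eta+\tau e]\le Y[\eta]$.

Average $X+8I\in\Gamma_k$ with its conjugate by the reflection in $e^\perp$, and add a nonnegative matrix. This gives $Y_0+8I-Ne\otimes e\in\Gamma_k$. Now consider
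\[
Z_\tau=Y_0+(8-\tau)I-(N-n\tau)\,e\otimes e,\qquad 0\le\tau\le\tau_1:=(N-8)/n .
\]
The vector $e$ is an eigenvector of $Z_\tau$, with an eigenvalue $\mu_i\le0$. As long as $Z_\tau\in\Gamma_k$, we have $\sigma_{k-1}(\mu|i)=\sigma_{k-1}(\mu)-\mu_i\sigma_{k-2}(\mu|i)\ge\sigma_{k-1}(\mu)$, and so
\[
\frac{d}{d\tau}\sigma_k(Z_\tau)=n\sigma_{k-1}(\mu|i)-(n-k+1)\sigma_{k-1}(\mu)\ge0 .
\]
Thus $Z_{\tau_1}\in\Gamma_k$. Since $Y\ge Y_0\ge Z_{\tau_1}+(\tau_1-8)I$ and $\tau_1>9$, we get $F(Y)>1$, a contradiction.
\end{proof}

\subsection{Equations with constant right-hand side}
The next lemma is Savin's small perturbation theorem \cite[Theorem 1.1]{Sa}, followed by the linear Schauder estimates.

\begin{lem}\label{lem:savin}
Let $G$ be a continuous nondecreasing function on symmetric matrices with $G(0)=0$. Assume that $\frac12I\le DG\le2I$ and $\|G\|_{C^3}\le C_0$ on $\{|N|\le c_0\}$. There are $\delta_0,C>0$, depending only on $n,c_0,C_0$, such that every viscosity solution of $G(D^2z)=0$ in $B_1$ with $|z|\le\delta_0$ satisfies $\|z\|_{C^3(B_{1/4})}\le C\|z\|_{L^\infty(B_1)}$.
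\end{lem}

\begin{lem}\label{lem:liou}
A solution of $F(D^2v)=c>0$ in $\R^n$ with $|D^2v|\le M$ is a quadratic polynomial.
\end{lem}

\begin{proof}
The operator $\widetilde F(X)=\min\{DF(Y):X\mid F(Y)=c,\ |Y|\le M\}$ is concave and uniformly elliptic. By \eqref{concave}, $\widetilde F(D^2v)=c$ almost everywhere, hence in the viscosity sense. Apply the Evans-Krylov estimate \cite[Theorem 6.6]{CC} in $B_R$ and let $R\to\infty$.
\end{proof}

\section{The Hessian potential estimate}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $L\ge1$ and $V\ne\emptyset$. Set
\[
\rho=(w-u)/L,\qquad \zeta=\rho^{24}\exp(|x|^2).
\]
In $V$ we have $|D\rho|\le1$ and $0<\rho\le\dist(\cdot,\partial V)\le1$. Constants $C$ depend only on $n,\lambda,\Lambda,L$.

\medskip\noindent\emph{Step 1: the test function.}
By averaging dilates of $\omega_f$, choose a smooth nondecreasing $\tilde\omega$ on $(0,\infty)$ with $\omega_f(r)\le\tilde\omega(r)\le\omega_f(2r)$. Put $\omega(r)=\sqrt r+\tilde\omega(r)/\lambda$. Then
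\begin{equation}\label{gosc}
g(y)\ge(1-\omega(r))\,g(x)\quad\text{if }|x-y|\le r .
\end{equation}
Define
\[
K=2n^2+2,\qquad J(r)=\int_0^r\omega(\tau)\frac{d\tau}{\tau},\qquad\psi=1-KJ .
\]
We have $\omega(r)\le J(3r)\le2\sqrt{3r}+\I^f(6r)/\lambda$. So we can fix $\varepsilon_0(n,\lambda)$ and $c(n)\le1/6$ such that, with $r_0=c(n)h$,
\[
KJ\le\tfrac1{24},\qquad K\omega\le\tfrac1{24}\qquad\text{on }(0,r_0].
\]

For $|e|=1$ and $s,t>0$, write $r=s+t$ and
\[
\mathcal D(x,e,s,t)=\frac{2}{st}\Big(\frac tr\,u(x+se)+\frac sr\,u(x-te)-u(x)\Big).
\]
This is twice the second divided difference of $\tau\mapsto u(x+\tau e)$ at the nodes $-t,0,s$. Since $u\in C^3$, the divided difference extends to a symmetric $C^1$ function of its three nodes, and $\mathcal D(x,e,0,0)=D^2u(x)[e]$. On the compact set where $x\in\overline V$, $|e|=1$, $s,t\ge0$ and $r\le r_0\rho(x)$, consider
\[
W=\frac{\zeta(x)\,\mathcal D(x,e,s,t)}{\psi(r)} .
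\]
Its maximum $W_*$ is positive. Taking $s=t=0$ gives
\begin{equation}\label{zero}
\zeta\,\mu_1(D^2u)\le W_*\quad\text{in }V.
\end{equation}
It therefore suffices to rule out $W_*>C_*/h$ for a large $C_*=C_*(n,\lambda,\Lambda,L)$. Assume that this inequality holds. We write $o(1)$ for quantities that tend to zero as $C_*\to\infty$, at a rate depending only on $n,\lambda,\Lambda,L$.

Fix a maximum point $(x,e,s,t)$ and let $m$ be the value of $\mathcal D$ there. Unless an argument is shown, $\rho$ and $g$ are evaluated at $x$, and $\omega$ and $\psi$ at $r$. Since $|Du|\le L$,
\begin{equation}\label{size}
m\ge\frac{C_*}{3h\rho^{24}}\ge1,\qquad mr\le4L .
\end{equation}
In particular $r<r_0\rho$, so this constraint is inactive.

We have $r>0$. Otherwise, increasing $s$ would change $\mathcal D$ by $O(s)$ and increase $1/\psi$ by at least $2K\sqrt s$. From \eqref{size} and $\omega\ge\sqrt r$ we now obtain
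\begin{equation}\label{small}
r\rho^{-4}=o(1)\,\omega .
\end{equation}

We also have $s,t>0$. Suppose for instance that $s=0$, and move the nodes from $(-t,0,0)$ to $(-t,-\tau,\tau)$. By symmetry the $\tau$-derivative of $\mathcal D$ vanishes at $\tau=0$. The length $r$ increases at unit rate. So the derivative of $\log W$ is at least $K\omega/r-C/\rho$, which is positive by \eqref{small}. This contradicts maximality.

Put
\[
x_0=x,\quad x_1=x+se,\quad x_2=x-te,\quad \theta_1=t/r,\quad\theta_2=s/r,
\]
and $X_i=D^2u(x_i)$. Since $\rho(x_i)\ge\rho/2$, \eqref{zero} yields
\begin{equation}\label{hess}
\mu_1(X_0)\le m/\psi\le\tfrac{24}{23}m,\qquad |X_i|\le Cm\quad(i=0,1,2).
\end{equation}
Let $\phi=\zeta(x)/\zeta(\cdot)$. By \eqref{size} and \eqref{hess}, at the point $x$,
\begin{equation}\label{phi}
\begin{gathered}
|D\phi|\le C/\rho,\qquad |D^2\phi|+|D^2\log\phi|\le C(\rho^{-2}+m/\rho),\\
st\,(\rho^{-2}+m/\rho)\le Cr/\rho .
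\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 2: sliding the points along the line.}
Let $\chi(\tau)=\tau\psi(\tau)$. For $(t_0,t_1,t_2)$ near $(0,s,-t)$, the inequality $W\le W_*$ reads
\begin{multline*}
(t_0-t_2)u(x+t_1e)+(t_1-t_0)u(x+t_2e)-(t_1-t_2)u(x+t_0e)\\
\le\frac{m}{2\psi}\,\phi(x+t_0e)\,(t_1-t_0)(t_0-t_2)\,\chi(t_1-t_2),
\end{multline*}
with equality at $(0,s,-t)$. Comparing second derivatives in each variable separately gives
\begin{gather*}
X_1[e]\le\frac m\psi\Big(\chi'(r)+\frac s2\chi''(r)\Big),\qquad
X_2[e]\le\frac m\psi\Big(\chi'(r)+\frac t2\chi''(r)\Big),\\
X_0[e]\ge m\Big(1-(s-t)\,D\phi\cdot e-\frac{st}2D^2\phi[e]\Big).
\end{gather*}
Now $\chi'=\psi-K\omega$ is nonincreasing. Using \eqref{small} and \eqref{phi}, we find
\begin{equation}\label{gap}
X_1[e],\,X_2[e]\le m(1-K\omega),\qquad X_0[e]\ge m(1-o(1)\omega).
\end{equation}
This gap will absorb the oscillation of $f$.

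Let $A=DF(X_0)$, let $a$ be its least eigenvalue, and write $\mu_1=\mu_1(X_0)$. By \eqref{hess} and \eqref{gap}, $X_0[e]\ge\frac{11}{12}\mu_1$. Project $e$ onto the sum of the eigenspaces of $X_0$ with eigenvalue at least $\mu_1/2$, and write the projection as $\kappa\xi$ with $|\xi|=1$ and $\kappa=e\cdot\xi>0$. Then $X_0[e]\le\frac12(1+\kappa^2)\mu_1$. Together with Lemma~\ref{lem:alg}, this gives
\begin{equation}\label{align}
\kappa^2\ge\frac56,\quad A[\xi]\le Ca,\quad am\ge\frac{g}{2n^2},\quad |AX_0|\le Cm\sqrt{a\tr A}.
\end{equation}

\medskip\noindent\emph{Step 3: moving the line.}
Set
\[
p=2-\frac{K\omega}{\psi}\in[1,2],\qquad \nu=\frac{D\rho}{\rho},\qquad q=D\log\zeta(x)=24\nu+2x .
\]
Define a vector $v\perp\xi$, a skew-symmetric matrix $P$ and a vector $z$ by
\[
v=\frac{q-(q\cdot\xi)\xi}{p\kappa},\qquad Py=(v\cdot y)\xi-(\xi\cdot y)v,\qquad z=P^Te .
\]
Then $|P|=|v|\le C/\rho$ and $z=\kappa v-(e\cdot v)\xi$. The vectors $z-\kappa v$ and $pz-q$ are multiples of $\xi$ of length at most $C/\rho$. Hence
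\begin{equation}\label{xi}
A[z-\kappa v]+A[pz-q]\le Ca\rho^{-2}.
\end{equation}

Consider the rotations $R_1=\exp(sP)$ and $R_2=\exp(-tP)$. Put $R_0=\theta_1R_1+\theta_2R_2$ and $\widetilde P=(R_1-R_2)/r$. Since $\theta_1s=\theta_2t$ and $\theta_1s^2+\theta_2t^2=st$,
\begin{equation}\label{rot}
|R_i-I|\le\frac{Cr}{\rho},\qquad |R_0-I|\le\frac{Cst}{\rho^2},\qquad|\widetilde P-P|\le\frac{Cr}{\rho^2}.
\end{equation}
For small $y\in\R^n$ the three points $x_i+R_iy$ are collinear, with gaps $s\ell(y)$ and $t\ell(y)$, where $\ell(y)=|e+\widetilde Py|$. Therefore $W\le W_*$ gives
\begin{equation}\label{move}
\sum_{i=1}^2\theta_i\,u(x_i+R_iy)-u(x+R_0y)\le\frac{mst}{2}\exp b(y),
\end{equation}
with equality at $y=0$, where
\[
b(y)=\log\phi(x+R_0y)+\log\frac{\ell(y)^2\,\psi(r\ell(y))}{\psi(r)} .
\]

The function $\tau\mapsto2\tau+\log\psi(r\exp\tau)$ has derivative $p$ at $0$, and it is concave because $\omega/\psi$ is nondecreasing. Thus, at $y=0$,
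\begin{gather*}
Db=p\widetilde P^Te-R_0^Tq,\\
D^2b\le R_0^T(D^2\log\phi)R_0+p\big(\widetilde P^T\widetilde P-2\widetilde P^Te\otimes\widetilde P^Te\big).
\end{gather*}
Replace $R_0$ by $I$ and $\widetilde P$ by $P$ in the resulting bound for $D^2b+Db\otimes Db$. By \eqref{phi} and \eqref{rot}, the error has norm at most $Cr\rho^{-3}\le\frac12$. Since $D^2\log\phi=24\nu\otimes\nu-24D^2\rho/\rho-2I$, we obtain $D^2b+Db\otimes Db\le H$, where
\[
H=24\nu\otimes\nu-\frac{24}{\rho}D^2\rho-\frac32I+p(P^TP-2z\otimes z)+(pz-q)\otimes(pz-q).
\]
Differentiating \eqref{move} twice, we conclude that
\begin{equation}\label{N}
N:=Z-\frac{mst}{2}H\le0,\qquad Z:=\sum_{i=1}^2\theta_iR_i^TX_iR_i-R_0^TX_0R_0 .
\end{equation}

\medskip\noindent\emph{Step 4: two bounds for $A:N$.}
By \eqref{phi} we have $st|H|\le Cr/\rho$. So \eqref{small}, \eqref{hess}, \eqref{gap} and \eqref{rot} give
\[
N[e]\le\theta_1X_1[e]+\theta_2X_2[e]-X_0[e]+Cmr/\rho\le-(K-1)m\omega .
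\]
As $N\le0$ and $A\ge aI$, it follows that
\begin{equation}\label{upper}
A:N\le a\tr N\le aN[e]\le-(K-1)\,am\,\omega .
\end{equation}

For the lower bound we first estimate $A:H$. We have $P^TP=v\otimes v+|v|^2\xi\otimes\xi$. By \eqref{align} and \eqref{xi},
\[
A:P^TP\le\frac{5}{4\kappa^2}A[z]+Ca\rho^{-2}\le\frac32A[z]+Ca\rho^{-2}.
\]
Writing $24\nu=pz-2x-(pz-q)$ and using $|x|\le1$, we also get
\[
24A[\nu]\le\frac3{24}\big(4A[z]+4\tr A+Ca\rho^{-2}\big)\le\frac12A[z]+\frac12\tr A+Ca\rho^{-2}.
\]
Finally, $A:D^2\rho\ge-g/L$ by \eqref{concave} and the $k$-convexity of $w$. Since $p\ge1$, the terms containing $A[z]$ have nonpositive sum. Hence
\begin{equation}\label{AH}
A:H\le-\tr A+Ca\rho^{-2}+C/\rho .
\end{equation}

Next we estimate $A:Z$. The matrices $R_1,R_2$ are orthogonal, so \eqref{concave} and \eqref{gosc} give
\[
A:R_i^TX_iR_i\ge F(X_i)=g(x_i)\ge(1-\omega)g\qquad(i=1,2).
\]
Expanding $R_0=I+(R_0-I)$ and using \eqref{align}, \eqref{rot} and Young's inequality,
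\begin{align*}
A:R_0^TX_0R_0&\le g+Cmst\rho^{-2}\sqrt{a\tr A}+Cm(st)^2\rho^{-4}\tr A\\
&\le g+mst\big(\tfrac12\tr A+Ca\rho^{-4}\big).
\end{align*}
Insert these bounds and \eqref{AH} into \eqref{N}. The terms containing $\tr A$ cancel. With \eqref{size} and \eqref{small} we are left with
\[
A:N\ge-g\omega-Cam\,r^2\rho^{-4}-Cr/\rho\ge-\big(g+o(1)(1+am)\big)\omega .
\]
Compare this with \eqref{upper} and divide by $am\omega$. Since $am\ge g/(2n^2)\ge\lambda^{1/k}/(2n^2)$, we obtain $K-1\le2n^2+o(1)$. For large $C_*$ this contradicts $K=2n^2+2$.
\end{proof}

\section{Interior Hessian continuity via potentials}\label{sec:cont}

Let $u$ solve \eqref{eq}, \eqref{bounds}, and fix $\alpha\in(0,1)$ and $x_0\in\Omega$. We call a quadratic polynomial $Q$ \emph{adapted} to $x_0$ if $F(D^2Q)=g(x_0)$. For such $Q$ define
\[
A_Q=DF(D^2Q),\quad S_Q(r)=x_0+rA_Q^{1/2}B_1,\quad E(Q,r)=r^{-2}\sup_{S_Q(r)}|u-Q| .
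\]
When $k=n$, the ellipsoids $S_Q(r)$ are the sections of $Q$. The constants in the following decay estimate do not depend on $|D^2Q|$.

\begin{lem}\label{lem:decay}
There are $\vartheta\in(0,1/8]$, $\delta\in(0,1)$ and $C$, depending only on $n,\lambda,\Lambda,\alpha$, with the following property. Suppose that $Q$ is adapted, $S:=S_Q(r)\Subset\Omega$, $E:=E(Q,r)\le\delta$ and $\varepsilon:=\osc_Sf\le\delta$. Then there is an adapted $Q'$ such that $S_{Q'}(\vartheta r)\subset S_Q(2\vartheta r)$ and
\begin{gather*}
E(Q',\vartheta r)\le\vartheta^\alpha E+C\varepsilon,\qquad \sup_S|Q'-Q|\le Cr^2E,\\
e^{-CE}A_Q\le A_{Q'}\le e^{CE}A_Q .
\end{gather*}
\end{lem}

\begin{proof}
Write $M=D^2Q$ and $A=A_Q$, and set
\[
v(y)=\frac{(u-Q)(x_0+rA^{1/2}y)}{r^2},\qquad G(N)=F(M+A^{-1/2}NA^{-1/2})-g(x_0).
\]
Then $|v|\le E$ and $G(D^2v)=\tilde g$ in $B_1$, with $|\tilde g|\le C\varepsilon$. Moreover $G(0)=0$ and $DG(0)=I$.

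We claim that $G$ satisfies the hypotheses of Lemma~\ref{lem:savin} with constants depending only on $n,\lambda,\Lambda$. In an orthonormal eigenbasis $(e_i)$ of $M$,
\[
\sigma_k(M-\tau e_i\otimes e_i)=\sigma_k(M)\big(1-k\tau a_i/g(x_0)\big).
\]
So $M-\frac{g(x_0)}{ka_i}e_i\otimes e_i\in\overline{\Gamma_k}$. Averaging over $i$ gives $M-\frac{g(x_0)}{nk}A^{-1}\in\overline{\Gamma_k}$. Hence $M+A^{-1/2}NA^{-1/2}\in\Gamma_k$ whenever $|N|<\lambda^{1/k}/(nk)$. On this ball, $(G+g(x_0))^k$ is a polynomial of degree at most $k$. By \eqref{concave} it takes values in $[0,(g(x_0)+\tr N)^k]$, so its coefficients are bounded. Its value at $0$ is at least $\lambda$, and the claim follows.

Apply Lemma~\ref{lem:dir} in $S$ to find $z$ with $G(D^2z)=0$ in $B_1$ and $z=v$ on $\partial B_1$. Then $|z|\le E$. Choose a small $c>0$ with $G(2cI)\ge c$, and let $b=c(|y|^2-1)-1$. Take $\theta=C'\varepsilon$ with $C'$ large, and $\delta$ so small that $\theta\le1/2$. By concavity, $(1-\theta)z+\theta b$ is a subsolution of the equation for $v$, and $(1-\theta)v+\theta b$ is a subsolution of the equation for $z$. Since $b\le v=z$ on $\partial B_1$, comparison gives $|v-z|\le C\varepsilon$.

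By Lemma~\ref{lem:savin}, $\|z\|_{C^3(B_{1/4})}\le CE$. Let $T$ be the second order Taylor polynomial of $z$ at $0$, and put
\[
Q'(x)=Q(x)+r^2\,T\big(r^{-1}A^{-1/2}(x-x_0)\big).
\]
This polynomial is adapted because $G(D^2T)=0$. Also
\[
A^{-1/2}A_{Q'}A^{-1/2}=DG(D^2T)=I+O(E).
\]
For small $\delta$ this proves every assertion except the decay. On $B_{2\vartheta}$ we have $|v-T|\le C\vartheta^3E+C\varepsilon$, with $C$ independent of $\vartheta$. It remains to fix $\vartheta$ with $C\vartheta\le\vartheta^\alpha$.
\end{proof}

\begin{prop}\label{prop:iter}
There is $\delta'=\delta'(n,\lambda,\Lambda,\alpha)>0$ with the following property. Suppose that $f$ is uniformly continuous, $Q_0$ is adapted to $x_0$, $S_0:=S_{Q_0}(r_0)\Subset\Omega$, and
\begin{equation}\label{start}
E(Q_0,r_0)\le\delta,\qquad\omega_f(\diam S_0)\le\delta'.
\end{equation}
Then the following hold for $d=|x-x_0|\le c$.
\begin{enumerate}
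\item There is an affine function $l$ such that $|u(x)-l(x)|\le C_\gamma d^{1+\gamma}$ for every $\gamma<1$.
\item If $\I^f(1)<\infty$, there is a quadratic polynomial $Q_\infty$ such that $|u(x)-Q_\infty(x)|\le Cd^2\big(d^\alpha+\I^f_\alpha(d)\big)$.
\end{enumerate}
Apart from $\gamma$, the constants depend only on $n,\lambda,\Lambda,\alpha,\omega_f,r_0$ and a bound for $|D^2Q_0|$.
\end{prop}

\begin{proof}
Choose $\delta'\le\delta$ with $C\delta'\le(1-\vartheta^\alpha)\delta$. Then Lemma~\ref{lem:decay} can be iterated indefinitely. With $r_j=\vartheta^jr_0$, it produces adapted polynomials $Q_j$ and nested ellipsoids $S_j=S_{Q_j}(r_j)$. Their diameters satisfy $d_j\le4^{-j}d_0$, and the excesses $E_j=E(Q_j,r_j)$ satisfy
\begin{equation}\label{rec}
E_{j+1}\le\vartheta^\alpha E_j+C\omega_f(d_j).
\end{equation}
The growth of the normalizing matrices is controlled by
\[
L_j^{-1}A_{Q_0}\le A_{Q_j}\le L_jA_{Q_0},\qquad L_j=\exp\Big(C\sum_{i<j}E_i\Big).
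\]
In particular $S_j\supset B(x_0,cr_jL_j^{-1/2})$, and so
\begin{equation}\label{coeff}
|D^i(Q_{j+1}-Q_j)(x_0)|\le CE_j\,r_j^{2-i}L_j^{i/2}\qquad(i=0,1,2).
\end{equation}

(1) By \eqref{rec}, $E_j\to0$ at a controlled rate. Hence $L_j\le C_\eta r_j^{-2\eta}$ for every $\eta\in(0,1)$. By \eqref{coeff}, $|D^2Q_j|\le C_\eta r_j^{-2\eta}$, and the affine parts of $Q_j$ at $x_0$ converge to some $l$. The same bounds give $|u-l|\le C_\eta r_j^2$ on $B(x_0,c_\eta r_j^{1+\eta})$. Thus $|u(x)-l(x)|\le C_\eta d^{2/(1+\eta)}$.

(2) Summing \eqref{rec} gives $\sum_jE_j\le C(E_0+\I^f(4d_0))<\infty$. Thus $L_j\le C$ and $d_j\le Cr_j$. Solving the recursion, we obtain
\[
\sum_{i\ge j}E_i\le C\vartheta^{\alpha j}+C\sum_{i\ge0}\min\{1,\vartheta^{\alpha(j-i)}\}\,\omega_f(Cr_i)\le C\big(r_j^\alpha+\I^f_\alpha(r_j)\big).
\]
Here we used $\I^f_\alpha(\tau h)\le\tau^\alpha\I^f_\alpha(h)$ for $\tau\ge1$. By \eqref{coeff}, $Q_j$ converges to a polynomial $Q_\infty$, and $|u-Q_\infty|\le Cr_j^2\sum_{i\ge j}E_i$ on $B(x_0,cr_j)$. This proves (2).
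\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
If $u$ is $C^2$ near $x_0$, then $w=u+\tau(R^2-|x-x_0|^2)$ on $B(x_0,R)$, with $R$ and $\tau$ small, shows strict $k$-convexity. We prove the converse and the estimate in two steps.

\medskip\noindent\emph{Step 1: $u$ is $C^{1,1}$ near $x_0$.}
Let $U$ and $w$ be as in the definition. After scaling, $U\subset B_1(0)$. Put $4\tau=(w-u)(x_0)$, and choose an open $U'\Subset U$ containing the compact set $\{w-u\ge\tau\}$. Let $\tilde w$ be a mollification of $w-2\tau$ that differs from it by less than $\tau/4$ on $\overline{U'}$.

By Lemma~\ref{lem:dir}, there are smooth solutions $u_i\to u$, uniformly in $U$, whose right-hand sides $f_i$ are mollifications of $f$. They satisfy \eqref{bounds} and $\omega_{f_i}\le\omega_f$. For large $i$ we have $U'\cap\{\tilde w>u_i\}\subset\{w-u\ge\tau\}$, and $\tilde w-u_i\ge\tau$ on a fixed neighborhood of $x_0$. Lemma~\ref{lem:grad} bounds $Du_i$ uniformly on $U'$. Theorem~\ref{thm:main}, applied in $U'$ with $h$ independent of $i$, then bounds $D^2u_i$ uniformly near $x_0$.

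\medskip\noindent\emph{Step 2: from $C^{1,1}$ to \eqref{modulus}.}
Suppose that $|D^2u|\le M$ in $\Omega''$ and $\Omega'\Subset\Omega''$. We claim that for some $r_0>0$, with the dependence stated in the theorem, every $x_0\in\Omega'$ has an adapted $Q_0$ satisfying $|D^2Q_0|\le2M$ and \eqref{start}.

If not, the claim fails for a sequence $u_i,f_i,x_i$ with the same bounds and radii $r_i\to0$. Let $l_i$ be the affine part of $u_i$ at $x_i$. A subsequence of $r_i^{-2}(u_i-l_i)(x_i+r_iy)$ converges locally uniformly to an entire solution of $F(D^2v)=c:=\lim g_i(x_i)$ with $|D^2v|\le M$. By Lemma~\ref{lem:liou}, $v$ is quadratic. Then
\[
l_i+c^{-1}g_i(x_i)\,r_i^2\,v\big((\cdot-x_i)/r_i\big)
\]
has the required properties for large $i$, a contradiction.

Proposition~\ref{prop:iter}(2) now gives a second order expansion at every point of $\Omega'$, with a uniform remainder. Compare the expansions at $x_1$ and $x_2$ on $B(x_1,|x_1-x_2|)$. This shows that $u\in C^2(\Omega')$ and proves \eqref{modulus} for nearby points. For distant points \eqref{modulus} follows from $|D^2u|\le M$.
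\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem~\ref{thm:cont} (with $\alpha>\beta$ in the H\"older case) and Lemma~\ref{lem:dir}, it suffices to check strict $k$-convexity at each $x_0\in\Omega$.

(1) Let $w_0$ be the smooth solution of $\sigma_k(D^2w_0)=\lambda/2$ with $w_0=u$ on $\partial\Omega$. Then $u\le w_0$. The inequality is strict in $\Omega$, because $w_0$ cannot touch $u$ from above. Take $w=w_0-\frac12(w_0-u)(x_0)$ and $U=\{x\in\Omega:\dist(x,\partial\Omega)>\tau\}$ with $\tau$ small.

(2) The function $u$ is strictly subharmonic, so $u(x_0)<-3\tau$ for some $\tau>0$. Mollify $u$ and add a small multiple of $|x|^2$. This gives a smooth $\tilde u$ near the compact set $\{u\le-\tau/2\}$, with $D^2\tilde u\in\Gamma_k$ and $|\tilde u-u|<\tau/4$. Choose a regular value $c\in(-2\tau,-\tau)$, and let $U$ be the component of $\{\tilde u<c\}$ containing $x_0$. The restriction of a matrix in $\Gamma_k$ to a hyperplane lies in $\Gamma_{k-1}$, so $U$ is admissible. Take $w=-3\tau$.

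(3) On a ball $U=B(x_0,R)\Subset\Omega$, the mollifications $u_\varepsilon$ by a radial kernel are $k$-convex and satisfy
\[
|u_\varepsilon-u|\le C\varepsilon^{1+\gamma},\qquad|D^2u_\varepsilon|\le C\varepsilon^{\gamma-1},\qquad\sigma_k(D^2u_\varepsilon)\ge\lambda .
\]
Hence $D^2u_\varepsilon-2\tau I\in\Gamma_k$ for $\tau=c\,\varepsilon^{(1-\gamma)(k-1)}$ with $c$ small. The condition $\gamma>1-2/k$ says that $\varepsilon^{1+\gamma}=o(\tau)$. For small $\varepsilon$, take $w=u_\varepsilon+\tau(R^2/2-|x-x_0|^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
The statement is local, so we may assume that $f$ is uniformly continuous. Since $|X|\le\tr X$ on $\Gamma_2$, approximation shows that $Du\in BV_{\rm loc}$, as observed in \cite{CT}. Hence, for almost every $x_0$, there is an affine $l$ such that
\[
v_r(y)=r^{-2}(u-l)(x_0+ry)
\]
converges in $L^1_{\rm loc}(\R^n)$ to a quadratic polynomial as $r\to0$; see \cite[Sections 6.1 and 6.4]{EG}.

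This convergence is locally uniform. Indeed, fix $R$, let $d(y)=R-|y|$, and let $y$ maximize $d^n|v_r|$ on $\overline{B_R}$. Then $|v_r|\le2^n|v_r(y)|$ on $B(y,d(y)/2)$. For $\eta\le1/4$, Lemma~\ref{lem:grad} gives
\[
|v_r(y)|\le C(\eta d(y))^{-n}\|v_r\|_{L^1(B_R)}+C\eta\big(|v_r(y)|+R^2\big).
\]
Taking $\eta$ small shows that the $v_r$ are locally uniformly bounded. By Lemma~\ref{lem:grad} they are also locally equicontinuous.

The limit therefore solves $F(D^2v)=g(x_0)$. So there are an adapted $Q$ and a small $r$ with $S_Q(r)\Subset\Omega$, $E(Q,r)\le\delta/8$ and $\omega_f(\diam S_Q(r))\le\delta'$. For $x$ near $x_0$, the polynomial $g(x)Q/g(x_0)$ is adapted to $x$ and has the same matrix $A_Q$. It satisfies \eqref{start} at $x$ with $r_0=r/2$. Proposition~\ref{prop:iter} thus applies, with uniform constants, at every point of a neighborhood of $x_0$. The union of these neighborhoods is the required open set.
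\end{proof}

\end{document}
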